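\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}

\title{Rapid Mixing, Local Certificates and Classical Algorithms for\\ Quantum Gibbs States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that rapid mixing of a quantum Gibbs sampler makes thermal expectation values easy to compute classically. Consider a finite-range Hamiltonian in any dimension, whose terms need not commute. Suppose that at one fixed temperature some quasi-local sampler in detailed balance mixes in polylogarithmic time on boxes. We give a deterministic classical algorithm that computes any local expectation value at that temperature to within $\eps$ in time $\exp(O(\log^{1-c}(1/\eps)))=\eps^{-o(1)}$. The classical algorithms previously known under this hypothesis take quasi-polynomial time, and the gap had been identified as a source of superpolynomial quantum advantage.

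If the sampler also mixes rapidly at all higher temperatures, we approximate the partition function in time $n^{1+o(1)}\eps^{-o(1)}$. The algorithm does not simulate the sampler. It solves small convex programs for identities satisfied by the Gibbs state, and mixing enters through the proof that these programs are feasible.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $H$ be a finite-range Hamiltonian on $n$ qubits in $\mathbb Z^d$, and let $\rho=e^{-\beta H}/Z$ be its Gibbs state. The Gibbs samplers of Chen, Kastoryano and Gily\'en \cite{CKG} and of Ding, Li and Lin \cite{DLL} are quantum analogues of Glauber dynamics. They are quasi-local, they satisfy detailed balance with respect to $\rho$, and a quantum computer can run them efficiently. When such a sampler mixes in polylogarithmic time, a quantum computer can estimate $\tr(O\rho)$ to within $\eps$, for a local observable $O$, in time polynomial in $1/\eps$.

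\begin{question}\label{q:one}
Does rapid mixing give quantum computers a superpolynomial advantage in estimating thermal expectation values?
\end{question}

There was reason to think that it does. Rapid mixing implies that $\tr(O\rho)$ is determined up to $\eps$ by a box whose side is about $\log(1/\eps)$ \cite{CLMP}. But such a box holds $\log^d(1/\eps)$ qubits, and treating it by brute force takes quasi-polynomial time. Trivedi, Franco Rubio and Cirac \cite{TFC} proposed gaps of this kind as a source of quantum advantage. \v{S}m\'id, Meister, Berta and Bondesan \cite[Remark III.5]{SMBB2} recently noted that, for rapidly mixing dynamics such as Gibbs samplers, quantum simulation retains a superpolynomial speed-up in the accuracy over known classical methods in every dimension $d\ge 2$.

Polynomial time classical algorithms are known at high temperature \cite{MH,PZC,SA} and for weak interactions \cite{MW,FFFRSS}. They rely on an expansion around a solvable model, and they stop at its radius of convergence. Rapid mixing was first proved in similar regimes \cite{RFA,BLMT,SMBB1}, but it is not tied to them, as is pointed out in \cite{SMBB1}. For instance, it holds for spin chains at every temperature \cite{CD,Kim}, and there is now a finite-size criterion for it \cite{RF}. Even the existence of a substantial polynomial separation for local observables has been raised as an open problem \cite{NA}.

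The same issue arises for $Z$. Rouz\'e, Stilck Fran\c{c}a and Alhambra \cite{RFA} combine rapid mixing with annealing to approximate $Z$ at high temperature in quantum time $\widetilde O(n^3\eps^{-2})$. On the classical side, Harrow, Mehraban and Soleimanifar \cite{HMS} gave a quasi-polynomial algorithm that applies when $Z$ has no complex zeros near $[0,\beta]$.

\begin{question}\label{q:two}
Can $Z$ be approximated classically in polynomial time whenever the sampler mixes rapidly along the annealing path?
\end{question}

For classical spins one attacks such questions by conditioning on spins one at a time, as in Weitz's algorithm \cite{W}. That tool is missing here, because a quantum Gibbs state conditioned on a measurement is in general not the Gibbs state of a finite-range Hamiltonian.

\subsection{Our Results}

The answer to Question~\ref{q:one} is no. Throughout, the dimension, the interaction range, the temperature and the constants in the mixing bound are fixed.

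\begin{theorem}[informal]
Suppose that at inverse temperature $\beta$ there is a quasi-local sampler in detailed balance that mixes in time $\operatorname{polylog}|Q|$ on every box $Q$. Then for some $c>0$, a deterministic classical algorithm computes any local expectation value to within $\eps$ in time $\exp(O(\log^{1-c}(1/\eps)))$, independent of $n$.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. The running time is smaller than every power of $1/\eps$, so it is asymptotically below the cost of estimating the expectation from samples of $\rho$. Nothing is assumed at any other temperature, and the algorithm need not be told which sampler mixes.

Here is an outline. Write $\eps=e^{-K}$. We may assume that there are only $K^{O(1)}$ qubits, and the goal is a running time of $\exp(K^{1-c})$. Imagine erasing a block of qubits and letting the sampler repair it for a short time. Doing this on $d+1$ shifted grids rebuilds the whole state from scratch, much as in the preparation scheme of Brand\~ao and Kastoryano \cite{BK}. Each repair $\mc K$ makes a small error, which is still far larger than $\eps$. We therefore look for an \emph{exact} equation
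\[
\rho=(\mc K+\mc F)\rho ,
\]
in which the correction $\mc F$ is small as a map on \emph{all} inputs and is a sum of short products of local maps. Iterating these equations writes $\rho$ as a sum over histories with few corrections, and each such history can be evaluated in subexponential time. Expansions in rare space-time errors are familiar for classical dynamics \cite{MS}.

The work lies in constructing $\mc F$. The obvious choice $\id-\mc K$ is small on $\rho$ but large on other states. In Section~\ref{sec:relations} we build an explicit linear space of maps that annihilate $\rho$ and use only real time evolution for time $O(\log K)$. In Section~\ref{sec:rebuild} we show that $\id-\mc K$ is close to this space. The main step is a local channel that fixes $\rho$ and turns every input into a state on which $\id-\mc K$ is small.

In Section~\ref{sec:certify} we find $\mc K$ and $\mc F$ by convex programming. We use a technique of Moitra \cite{Moi}: an ideal process proves that a program is feasible, and a separate argument shows that every feasible point certifies the answer. Convex programs over equilibrium conditions were also used by Fawzi, Fawzi and Scalet \cite{FFS} to bound thermal expectation values.

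\subsection{Further Applications}

Integrating the energy over the temperature answers Question~\ref{q:two}.

\begin{corollary}\label{cor:Z}
Suppose that the hypothesis holds, with the same constants, at every $\beta'\in(0,\beta]$. Then a deterministic classical algorithm approximates $Z$ within a factor $1\pm\eps$ in time
\[
n\cdot\exp\big(O(\log^{1-c}(n/\eps))\big)=n^{1+o(1)}\eps^{-o(1)} .
\]
\end{corollary}

In particular this holds unconditionally in the range of temperatures covered by \cite[Theorem 1]{RFA}, where it is asymptotically faster than the quantum algorithm given there. Our results concern expectation values only. Sampling measurement outcomes from a Gibbs state can be classically hard even when preparing it is easy \cite{BCL}.

\section{Preliminaries}

Let $\Lambda\subset\mathbb Z^d$ be a box, meaning a product of intervals, with one qubit at each of its $n$ sites. Distances are in the $\ell_\infty$ norm, and $X^{+w}$ is the set of sites of $\Lambda$ within distance $w$ of $X$. Let $H=\sum_X h_X$, where $X$ ranges over sets of diameter at most $r_0$, and $h_X$ is Hermitian, supported on $X$ and of norm at most one. For a box $Q\subseteq\Lambda$, let $\rho_Q$ be the Gibbs state of $H_Q=\sum_{X\subseteq Q}h_X$.

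A \emph{map} is a linear map on operators. Its dual is defined by $\tr(\mc X^*(O)\sigma)=\tr(O\,\mc X(\sigma))$, so $\mc X^*$ depends linearly on $\mc X$. We use the diamond norm, and the submultiplicative norm
\[
\|\mc X\|_\flat=\max(\|\mc X\|_\diamond,\|\mc X^*\|_\diamond),
\]
which controls the action of both $\mc X$ and $\mc X^*$ in both trace norm and operator norm. A \emph{Pauli map} is a map $\sigma\mapsto P\sigma P'$ with Pauli strings $P,P'$. These form a basis, and the coefficients of $\mc X$ in it are at most $\|\mc X\|_\diamond$ in modulus. The erasure of a set $X$ is the channel $\mc R_X(\sigma)=4^{-|X|}\sum_P P\sigma P$, summed over Pauli strings on $X$. It is self-dual.

\begin{definition}\label{def:sampler}
A \emph{sampler} is a family of Lindbladians $\mc L^Q_y$, for boxes $Q\subseteq \Lambda$ and $y\in Q$, with $\mc L_y^Q$ supported on $Q$, such that for constants $C_0$ and $0<\alpha\le1$:
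\begin{enumerate}
\item[(1)] $\mc L_y^Q(\rho_Q^{1/2}Y\rho_Q^{1/2})=\rho_Q^{1/2}\,\mc L_y^{Q*}(Y)\,\rho_Q^{1/2}$ for all $Y$ (KMS detailed balance);
\item[(2)] $\|\mc L_y^Q\|_\flat\le C_0$, and $\|\mc L_y^Q-\mc L_y^{Q\cap y^{+r}}\|_\flat\le C_0e^{-r^\alpha}$ for all $r\ge 0$.
\end{enumerate}
It \emph{mixes rapidly} if $\|\exp(t\sum_{y\in Q}\mc L_y^Q)\sigma-\rho_Q\|_1\le 1/2$ at $t=C_0\log^{C_0}(2+|Q|)$, for every box $Q$ and every state $\sigma$.
\end{definition}

Taking $Y=\one$ gives $\mc L_y^Q\rho_Q=0$. Condition (2) follows from the Lieb--Robinson bound whenever $\mc L_y^Q$ is an integral, against kernels with stretched exponential tails, of left and right multiplications by a bounded number of time-evolved operators at $y$. This covers the Gaussian sampler of \cite{CKG} and the samplers of \cite{DLL} with single-site couplings and a fixed Gevrey filter. Implied constants below may depend on $d,r_0,\beta,C_0$ and $\alpha$.

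We need four standard facts. Write $P(t)=e^{itH}Pe^{-itH}$, where $\|P\|\le 1$ and $P$ is supported on $X$.
\begin{enumerate}
\item[(F1)] For real $t$, the operator $P(t)$ is within $O(|X|)e^{O(|t|)-\Omega(v)}$ of one supported on $X^{+v}$ \cite{LR,BHV}.
\item[(F2)] There is a constant $0<\tau\le1$ such that $\|P(t)\|\le 2^{|X|}$ for $|\mathrm{Im}\, t|\le\tau$. This holds because the $k$-fold commutator with $H$ has norm at most $O(1)^k|X|(|X|+1)\cdots(|X|+k-1)$.
\item[(F3)] If two states on $DF$ are at trace norm distance at most $\eta\le1/2$, and $D$ consists of $|D|$ qubits, then their mutual informations $I(D:F)$ differ by $O(\eta|D|+\eta\log(1/\eta))$ \cite{AF,Win}.
\item[(F4)] For every state $\Xi$ on $CAF$ there is a channel $\mc Z$ from $A$ to $AF$ with $\|\Xi-\mc Z(\Xi_{CA})\|_1\le2\sqrt{I(C:F|A)_\Xi}$ \cite{FR}.
\end{enumerate}

Put $\mc L_y=\mc L_y^\Lambda$ and $\mc L_y^{(r)}=\mc L_y^{y^{+r}}$, and define the channels
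\[
\Phi_{S,t}=\exp\Big(t\sum_{y\in S}\mc L_y\Big),\qquad \Phi^{(r)}_{S,t}=\exp\Big(t\sum_{y\in S}\mc L^{(r)}_y\Big).
\]
The first satisfies detailed balance, and the second is supported on $S^{+r}$. Let $a=\alpha/(8d+8)$. The next lemma is a crude form of the Lieb--Robinson bound for Lindbladians \cite{Pou}.

\begin{lemma}\label{lem:cone}
Let $w$ be large, $r=\lceil w^{1/(4d+4)}\rceil$, $t\le w^{1/4}$ and $|S|\le e^{w^a}$.
\begin{enumerate}
\item[(1)] $\|\Phi_{S,t}-\Phi^{(r')}_{S,t}\|_\diamond\le e^{-w^a}$ for all $r'\ge r$.
\item[(2)] Let $\|O\|\le1$, with $O$ supported on $X$ and a reference system. Then $\Phi_{S,t}^*O$ is within $e^{-w^a}$ of $(\Phi^{(r)}_{S\cap X^{+w/2},t})^*O$, which acts trivially on $\Lambda\setminus X^{+w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Duhamel's formula, truncation costs at most $t|S|C_0e^{-r^\alpha}$, and $r^\alpha\ge w^{2a}$. This proves (1).

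For (2), let $\mc G_y=\mc L_y^{(r)*}$, let $O_t=(\Phi^{(r)}_{S,t})^*O$, and let $u_y(t)=\|\mc G_yO_t\|$. The terms at distance more than $2r$ from $y$ commute with $\mc G_y$ and generate a contraction. Hence
\[
u_y(t)\le u_y(0)+\nu\int_0^t\max_{|y'-y|\le 2r}u_{y'}(t')\,dt',\qquad \nu=C_0(4r+1)^d .
\]
We have $u_y\le C_0$ always, and $u_y(0)=0$ when $y\notin X^{+r}$. Iterating gives $u_y(t)\le C_0(\nu t)^k/k!$ for $y\notin X^{+(2k+1)r}$. Since $\nu t r=O(\sqrt w)$, this is at most $e^{-\sqrt w}$ for $y\notin X^{+w/2}$. So deleting those terms costs at most $t|S|e^{-\sqrt w}$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose the sampler mixes rapidly. Let $\|O\|\le1$, with $O$ supported on a box $X$ of constant diameter. For large $K$, let $w=\lceil(3K)^{1/a}\rceil$ and $Q=X^{+2w}$. Then $|\tr(O\rho_\Lambda)-\tr(O\rho_Q)|\le e^{-2K}$.
\end{lemma}

\begin{proof}
Let $t=w^{1/4}$. We have $\tr(O\rho_\Lambda)=\tr(\Phi_{Q,t}^*(O)\rho_\Lambda)$. Apply Lemma~\ref{lem:cone}(2) once in $\Lambda$ and once in the system $Q$. The two approximations coincide, so $\Phi^*_{Q,t}O$ is within $2e^{-w^a}$ of the evolution of $O$ under the sampler of $Q$. By mixing, the latter is within $e^{-w^a}$ of $\tr(O\rho_Q)\one$.
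\end{proof}

\paragraph{Conventions.} In Sections \ref{sec:relations}--\ref{sec:certify} we replace $\Lambda$ by this box. Thus $|\Lambda|\le N$, where $N\ge K$ is a fixed power of $K$, and $K$ is sufficiently large. We write $\rho=\rho_\Lambda$ and set
\[
M=N^2,\qquad T=\lceil K^\xi\rceil,\qquad \delta=e^{-\sqrt T}.
\]
A quantity is \emph{negligible} if it is $e^{-\Omega(M)}$. It stays negligible when multiplied by $e^{O(N)}$. Every length scale introduced below is at most a power of $T$ whose exponent depends only on $d$ and $\alpha$. We choose $\xi>0$ so small that the largest scale, called $\ell$, satisfies
\begin{equation}\label{eq:xi}
\ell^{2d+1}\le K^{1/(2d+2)} .
\end{equation}
Rapid mixing gives
\begin{equation}\label{eq:mix}
\|\Phi_{\Lambda,t}\sigma-\rho\|_1\le 2\exp(-t/\operatorname{polylog}K)\quad\text{for all states }\sigma .
\end{equation}
Comparing $\Phi_{S,t}$ with $\Phi_{\Lambda,t}$ by Lemma~\ref{lem:cone}(2), we obtain the following. If $w\ge T$, $S\supseteq X^{+w}$, and $O$ is supported on $X$, then
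\begin{equation}\label{eq:relax}
\|\Phi^*_{S,w^{1/4}}O-\tr(O\rho)\one\|\le3e^{-w^a}\|O\| .
\end{equation}

\section{Identities for the Gibbs State}\label{sec:relations}

\subsection{Filters}

Imaginary time evolution is not local at low temperature. As in quantum belief propagation \cite{Has}, we trade it for an average of real time evolutions. We need kernels that decay doubly exponentially, so let
\[
\gamma(t)=\exp\Big(1-\cosh\frac t{1+\beta}\Big).
\]
This function is entire, $\gamma(0)=1$, and $|\gamma(t+iy)|\le \bar\gamma(t):=\exp(1-\frac12\cosh\frac t{1+\beta})$ for real $t$ and $|y|\le1+\beta$. For an interval $I$ put $k_I(t)=\frac{\gamma(t)}{2\pi}\int_Ie^{-it\omega}d\omega$, and define
\[
\varphi_W=k_{[-W,W]},\qquad \chi_1=k_{[-M,0]},\qquad\chi_2=k_{[0,M]},\qquad k^\pm(t)=k(t\pm i\beta/2).
\]
Note that $\chi_1+\chi_2=\varphi_M$. On the real line,
\begin{equation}\label{eq:kernels}
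|\chi_1|,\ |\chi_1^+|,\ |\chi_2|,\ |\chi_2^-|\le M\bar\gamma,\qquad |\varphi_W^\pm|\le e^{O(W)}\bar\gamma .
\end{equation}
For a Hermitian matrix $G$ and a matrix $Y$, write $Y(t)=e^{itG}Ye^{-itG}$ and $k[Y]=\int_{\mathbb R} k(t)Y(t)\,dt$.

\begin{lemma}\label{lem:filter}
\begin{enumerate}
\item[(1)] $k[Y]\,e^{-\beta G/2}=e^{-\beta G/2}\,k^+[Y]$ for each of the kernels above.
\item[(2)] If, in some norm, $\|Y(t)\|\le B$ for $|\mathrm{Im}\,t|\le\tau$, then $\|\varphi_W[Y]-Y\|=O(Be^{-\tau W})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $e^{\beta G/2}Y(t)e^{-\beta G/2}=Y(t-i\beta/2)$ and shift the contour. For (2), write $\varphi_W(t)=\gamma(t)(e^{iWt}-e^{-iWt})/(2\pi it)$ and move the contour to $\mathrm{Im}\,t=-\tau$. There the second exponential is small. Now move the first term to $\mathrm{Im}\,t=\tau$, where it too is small. This picks up the residue $Y$ at the origin.
\end{proof}

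We filter operators using $G=H$. We filter \emph{maps} using $G=\mathbb H$, where $\mathbb H(\sigma)=H\sigma+\sigma H$. For real $t$, the map $e^{it\mathbb H}$ multiplies on both sides by a unitary, so $\|\mc X(t)\|_\flat=\|\mc X\|_\flat$. If $\mc X$ is the Pauli map $\sigma\mapsto P\sigma P'$, then $\mc X(t)$ is $\sigma\mapsto P(t)\sigma P'(-t)$. Finally, the map $\Gamma(Y)=\rho^{1/2}Y\rho^{1/2}$ is a multiple of $e^{-\beta\mathbb H/2}$.

\subsection{Relations}

Fix a scale $s\ge T$ and a box $C$ of diameter at most $s$. Set
\[
W=s^{d+1},\qquad v=\lceil s^{(d+2)/a}\rceil,\qquad R=R(s)=2\lceil v^{(d+2)/\alpha}\rceil .
\]
We combine three identities, each an instance of Lemma~\ref{lem:filter}(1).

The first describes an erasure as a change of density. For $X\in\{\emptyset,C\}$, summing over Pauli strings on $X$, let
\[
\widetilde{\mc R}_X(\sigma)=4^{-|X|}\sum_P\varphi_W[P]\,\sigma\,\varphi_W[P]^\dagger,\qquad
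f_X=4^{-|X|}\sum_P\varphi_W^+[P]\,\varphi_W^+[P]^\dagger .
\]
Then $\widetilde{\mc R}_X\rho=\Gamma(f_X)$ and $\|f_X\|\le e^{O(W)}$.

The second turns an arbitrary map $\mc X$ into a pair in exact detailed balance:
\[
\mc X'=\chi_1[\mc X]+\chi_2^-[\mc X^*],\qquad \mc X''=\chi_1^+[\mc X]+\chi_2[\mc X^*],\qquad\text{so that}\qquad \mc X'\Gamma=\Gamma\mc X'' .
\]

The third turns a density back into a map acting on $\rho$:
\[
\mc S_g(\sigma)=\chi_2^-[g]\,\sigma+\sigma\,\chi_1^+[g],\qquad\text{so that}\qquad \mc S_g\,\rho=\Gamma(\varphi_M[g]).
\]

\begin{definition}
For a map $\mc X$ supported on $C^{+R}$ and $X\in\{\emptyset,C\}$, let
\[
\mc J_X(\mc X)=\mc X'\,\widetilde{\mc R}_X-\mc S_{g},\qquad g=\mc X''(f_X).
\]
A \emph{relation} for $(C,s)$ is a finite sum $\sum_i\mc Y_i\,\mc J_{X_i}(\mc X_i)$, where the maps $\mc Y_i$ and $\mc X_i$ are supported on $C^{+R}$. Its \emph{size} is $\sum_i\|\mc Y_i\|_\diamond\|\mc X_i\|_\diamond$.
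\end{definition}

Relations depend only on $H$ and $\beta$, and $\mc J_X(\mc X)$ is linear in $\mc X$.

\begin{lemma}\label{lem:sound}
If $\mc J$ is a relation of size $e^{O(N)}$, then $\|\mc J\rho\|_1$ is negligible.
\end{lemma}

\begin{proof}
The three identities give $\mc J_X(\mc X)\rho=\Gamma(g-\varphi_M[g])$, whose trace norm is at most $\|g-\varphi_M[g]\|$. Since $\|H\|=O(N)$ and $|C^{+R}|\le N$, we have $\|g(t)\|\le e^{O(N)}\|\mc X\|_\diamond$ for $|\mathrm{Im}\,t|\le\tau$. Apply Lemma~\ref{lem:filter}(2).
\end{proof}

\subsection{What Can Relations Express?}

If the sampler runs on a region much larger than $C$, it repairs the erasure of $C$. The next lemma says that a relation witnesses this.

\begin{lemma}\label{lem:express}
Let $X\in\{\emptyset,C\}$, let $C^{+2v}\subseteq S\subseteq C^{+5v}$, and let $\Psi=\Phi^{(v)}_{S,v^{1/4}}$. There is a relation $\mc J$ of size one with $\|\Psi\mc R_X-\id-\mc J\|_\diamond\le e^{-6s}$.
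\end{lemma}

\begin{proof}
Let $t=v^{1/4}$, $\Phi=\Phi_{S,t}$ and $\mc X=\Phi_{S,t}^{(R/2)}$. We take $\mc J=\mc J_X(\mc X)$. Since $t|S|=O(v^{d+1/4})$ and $(R/2)^\alpha\ge v^{d+2}$, Duhamel's formula gives
\[
\|\mc X-\Phi\|_\flat\le C_0t|S|\,e^{C_0t|S|-(R/2)^\alpha}\le e^{-v}.
\]
Detailed balance says that $\Phi^*=\Gamma^{-1}\Phi\Gamma$. By Lemma~\ref{lem:filter}(1), $\chi_2^-[\Phi^*]=\chi_2[\Phi]$ and $\chi_1^+[\Phi]=\chi_1[\Phi^*]$. Hence $\Phi'=\varphi_M[\Phi]$ and $\Phi''=\varphi_M[\Phi^*]$. In the strip $|\mathrm{Im}\,t|\le\tau$, the evolutions of $\Phi$ and $\Phi^*$ have norm $e^{O(N)}$. So by Lemma~\ref{lem:filter}(2), $\Phi'-\Phi$ and $\Phi''-\Phi^*$ are negligible. Using linearity and \eqref{eq:kernels}, we conclude that
\begin{equation}\label{eq:pair}
\|\mc X'-\Phi\|_\flat,\ \|\mc X''-\Phi^*\|_\flat= O(Me^{-v}).
\end{equation}

By (F2) and Lemma~\ref{lem:filter}(2), $\|\varphi_W[P]-P\|=O(2^{|C|}e^{-\tau W})=e^{-\Omega(W)}$. Therefore $\|\widetilde{\mc R}_X-\mc R_X\|_\diamond=e^{-\Omega(W)}$. Together with \eqref{eq:pair} and Lemma~\ref{lem:cone}(1), this gives
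\[
\|\mc X'\widetilde{\mc R}_X-\Psi\mc R_X\|_\diamond=e^{-\Omega(W)} .
\]

It remains to compare $\mc S_g$ with the identity. We have $\tr(f_X\rho)=\tr(\widetilde{\mc R}_X\rho)=1\pm e^{-\Omega(W)}$. By (F1) and \eqref{eq:kernels}, $f_X$ is within $e^{O(W)-\Omega(v)}$ of an operator supported on $C^{+v}$. Since $v^a\ge sW$, the decay in \eqref{eq:relax} outweighs $\|f_X\|\le e^{O(W)}$, and so $\|\Phi^*f_X-\one\|=e^{-\Omega(W)}$. By \eqref{eq:pair}, also $\|g-\one\|=e^{-\Omega(W)}$. Finally $\mc S_{\one}=(\int\varphi_M)\,\id$ differs negligibly from $\id$, and $\|\mc S_g-\mc S_{\one}\|_\diamond=O(M)\|g-\one\|$. As $W\ge s^2$, the total error is at most $e^{-6s}$.
\end{proof}

\section{A Rebuilding Procedure}\label{sec:rebuild}

Lemma~\ref{lem:express} needs a margin far wider than the erased box, so it cannot be used directly to rebuild the lattice. In this section we derive from it a version with a thin margin.

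\subsection{An Equilibrating Channel}

The following lemma converts maps that are small on $\rho$ into maps that are small on every input. Time averages were used to construct recovery maps by Chen and Rouz\'e \cite{CR}.

\begin{lemma}\label{lem:equil}
Let $C$ be a box of diameter at most $s$, where $s\ge T$. There is a channel $\mc M$ supported on $C^{+R(s)}$ with the following properties.
\begin{enumerate}
\item[(1)] $\|\mc M-\id-\mc J\|_\diamond\le e^{-2s}$ for a relation $\mc J$ of size at most $2e^{3s}$. In particular $\|\mc M\rho-\rho\|_1\le e^{-s}$.
\item[(2)] Every Hermiticity-preserving map $\mc A$ supported on $C$ satisfies
\[
\|\mc A\mc M\|_\diamond\le\|\mc A\rho\|_1+e^{-s}\|\mc A\|_\diamond .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=v^{1/4}$, $D=C^{+3v}$ and $m=\lceil e^{3s}\rceil$. Define
\[
\mc N=\Phi^{(v)}_{C^{+2v},t}\,\mc R_C,\qquad \overline{\mc N}=\frac1m\sum_{j=0}^{m-1}\mc N^j,\qquad \Psi=\Phi^{(v)}_{D^{+2v},t},\qquad\mc M=\overline{\mc N}\,\Psi .
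\]
The channel $\mc N$ is supported on $D$. We can write $\overline{\mc N}-\id=\mc Y(\mc N-\id)$, where $\mc Y$ is a polynomial in $\mc N$ with $\|\mc Y\|_\diamond\le m$. Thus $\mc M-\id=\overline{\mc N}(\Psi-\id)+\mc Y(\mc N-\id)$. Applying Lemma~\ref{lem:express} to both terms, and then Lemma~\ref{lem:sound}, proves (1). It also shows that $\|\mc N\rho-\rho\|_1\le2e^{-6s}$.

For (2), recall that the diamond norm of a Hermiticity-preserving map is attained on a state $\sigma$ of the system and a reference. Let $\Xi=\mc M\sigma$. By \eqref{eq:relax}, the marginal of $\Psi\sigma$ on $D$ is within $4e^{-v^a}$ of the marginal $\rho|_D$. The channel $\overline{\mc N}$ acts on $D$ and moves $\rho|_D$ by at most $2me^{-6s}$. Hence
\[
\|\Xi_D-\rho|_D\|_1\le e^{-2s}.
\]

Next we show that $\Xi$ is nearly a Markov chain. Let $A=D\setminus C$, and let $F$ consist of $\Lambda\setminus D$ and the reference. Because of the averaging, $\|\mc N\Xi-\Xi\|_1\le2/m$. Because $\mc N$ begins by erasing $C$, the state $\mc N\Xi$ is obtained from $\Xi_{AF}$ by a channel from $A$ to $D$. By data processing, $I(D:F)_{\mc N\Xi}\le I(A:F)_\Xi$. So by (F3),
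\[
I(C:F|A)_\Xi=I(D:F)_\Xi-I(A:F)_\Xi=O\big((|D|+s)e^{-3s}\big).
\]
By (F4) there is a channel $\mc Z$ from $A$ to $AF$ with $\|\Xi-\mc Z(\Xi_D)\|_1\le e^{-s}/2$. This channel does not act on $C$, so it commutes with $\mc A$. Therefore
\[
\|\mc A\Xi\|_1\le\|\mc A\Xi_D\|_1+\tfrac12e^{-s}\|\mc A\|_\diamond\le\|\mc A(\rho|_D)\|_1+e^{-s}\|\mc A\|_\diamond ,
\]
and $\|\mc A(\rho|_D)\|_1\le\|\mc A\rho\|_1$.
\end{proof}

\subsection{How Far Does an Erasure Spread?}

We now show that an erasure of any size can be repaired by running the sampler in a thin neighborhood of it. Set
\[
s_0=\lceil T^{2/\alpha}\rceil,\qquad R_0=s_0+R(2s_0),\qquad w=(2T^2+1)R_0 .
\]
Note that $w^{1/4}\ge T$ and $w^a\ge T$.

\begin{lemma}\label{lem:repair}
For every $B\subseteq\Lambda$, the channel $\mc K_0=\Phi^{(w)}_{B^{+w},T}\,\mc R_B$ satisfies $\|\mc K_0\rho-\rho\|_1\le\delta^2$.
\end{lemma}

\begin{proof}
Let $S=B^{+w}$ and $\sigma_t=\Phi_{S,t}\mc R_B\rho$. We will show that
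\begin{equation}\label{eq:far}
\|\mc L_y\sigma_t\|_1\le e^{-T}\qquad\text{for all }y\notin S\text{ and }t\le T .
\end{equation}
Given this, Duhamel's formula puts $\sigma_T$ within $NTe^{-T}$ of $\Phi_{\Lambda,T}\mc R_B\rho$. The lemma then follows from \eqref{eq:mix} and Lemma~\ref{lem:cone}(1).

The truncated terms annihilate $\rho$ only approximately, and the argument of Lemma~\ref{lem:cone} would amplify this error too much. We work with the exact terms and control their tails by Lemma~\ref{lem:equil}. Let $\eta=e^{-T^2/7}$. By quasi-locality, $\|[\mc L_y,\mc L_{y'}]\|_\diamond=O(e^{-(|y-y'|/2-1)^\alpha})$ when $|y-y'|\ge2$. So for some $r_1=\operatorname{polylog}K$, the map
\[
\mc A_y=\sum_{y'\in S:\,|y'-y|>r_1}[\mc L_y,\mc L_{y'}]
\]
has $\|\mc A_y\|_\diamond\le1/N$. It preserves Hermiticity, and $\mc A_y\rho=0$. Drop the summands with $|y'-y|>s_0/2$ and truncate the others at radius $s_0/2$. This gives a map supported on $y^{+s_0}$, within $O(N)e^{-(s_0/5)^\alpha}\le\eta/4$ of $\mc A_y$.

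Let $\mc M_y$ be the channel of Lemma~\ref{lem:equil} for the box $y^{+s_0}$ at scale $2s_0$. It is supported on $y^{+R_0}$, and $\|\mc A_y\mc M_y\|_\diamond\le\eta$. Put $\mc B_y=\id-\mc M_y$. Then for every state $\sigma$,
\begin{equation}\label{eq:tail}
\|\mc A_y\sigma\|_1\le\tfrac1N\|\mc B_y\sigma\|_1+\eta .
\end{equation}

Now differentiate $\mc L_y\sigma_t$, and commute $\mc L_y$ past the terms at distance more than $r_1$. Those terms generate a contraction, so
\[
\|\mc L_y\sigma_t\|_1\le\|\mc L_y\sigma_0\|_1+\int_0^t\Big(\|\mc A_y\sigma_{t'}\|_1+C_0\sum_{|y'-y|\le r_1}\|\mc L_{y'}\sigma_{t'}\|_1\Big)dt' .
\]
Do the same for $\mc B_y\sigma_t$ with the terms at distance more than $2R_0$. Their commutators with $\mc B_y$ have total norm at most $4NC_0e^{-R_0^\alpha}\le\eta$, so
\[
\|\mc B_y\sigma_t\|_1\le\|\mc B_y\sigma_0\|_1+\int_0^t\Big(\eta+2\sum_{|y'-y|\le2R_0}\|\mc L_{y'}\sigma_{t'}\|_1\Big)dt' .
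\]
Let $u_y(t)=\|\mc L_y\sigma_t\|_1+\frac1N\|\mc B_y\sigma_t\|_1$. Each sum has at most $N$ terms, so with \eqref{eq:tail} we get
\[
u_y(t)\le u_y(0)+\int_0^t\Big(2\eta+\nu\max_{|y'-y|\le2R_0}u_{y'}(t')\Big)dt',\qquad\nu=C_0(2r_1+1)^d+3=\operatorname{polylog}K .
\]
We always have $u_y\le C_0+2$. If $y\notin B^{+R_0}$, then $\mc R_B$ commutes with $\mc B_y$ and with $\mc L_y^{(R_0)}$, and hence $u_y(0)\le\eta$. For $y\notin S$ we may iterate the inequality $k=T^2$ times, which gives
\[
u_y(t)\le(1+2T)\,\eta\, e^{\nu T}+(C_0+2)\frac{(\nu T)^k}{k!}\le e^{-T}.
\]
This proves \eqref{eq:far}.
\end{proof}

\subsection{Rebuilding the Lattice}

Let $g_0=(2d+7)w$ and $b=(d+1)g_0$. For $j=1,\dots,d+1$, \emph{layer} $j$ is the partition of $\Lambda$ by the grid of cubes of side $b$ with a corner at $(jg_0,\dots,jg_0)$. Its parts are called \emph{cells}. The \emph{core} of a cell consists of its sites whose coordinates are all at distance more than $2w$ from $jg_0+b\mathbb Z$. If $B$ is the core of $C$, then $B^{+2w}\subseteq C$.

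Let $B_j$ be the union of the cores in layer $j$. We track the sites that may still remember the initial state by setting
\[
U_0=\Lambda,\qquad U_j=(U_{j-1}\setminus B_j)^{+w}.
\]

\begin{claim}\label{claim:empty}
$U_{d+1}=\emptyset$.
\end{claim}

\begin{proof}
For each $j$, a site of $U_{d+1}$ has a coordinate within $(d+3)w$ of $jg_0+b\mathbb Z$. Two of the $d+1$ values of $j$ must use the same coordinate. That would force $g_0\le2(d+3)w$.
\end{proof}

\begin{definition}
A map $\mc K$ supported on a cell $C$ of layer $j$ is \emph{forgetful} if $\mc K^*\one=\one$ and $\mc K^*$ sends operators supported on $C\setminus U_j$ to operators supported on $C\setminus U_{j-1}$.
\end{definition}

These conditions just fix certain entries of the matrix of $\mc K^*$, in the basis of Pauli strings, to be $0$ or $1$. We do not require complete positivity.

\begin{theorem}\label{thm:feasible}
For every cell $C$ there are a forgetful map $\mc K$ and a relation $\mc J$ for $(C,b)$, of size at most $4e^{3b}$, such that
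\[
\|\mc K\|_\diamond\le1+\delta/4,\qquad\|\id-\mc K-\mc J\|_\diamond\le\delta/4 .
\]
\end{theorem}

\begin{proof}
Let $C$ be in layer $j$ and have core $B$. Let $\mc K_0$ be as in Lemma~\ref{lem:repair}. It is supported on $C$. Put $\mc A=\id-\mc K_0$, and take $\mc M$ and its relation $\mc J_0$ from Lemma~\ref{lem:equil} at scale $b$. Then $\mc A=\mc A\mc M-\mc A(\mc M-\id)$. So the relation $\mc J=-\mc A\mc J_0$ satisfies
\[
\|\id-\mc K_0-\mc J\|_\diamond\le\|\mc A\mc M\|_\diamond+2e^{-2b}\le\delta^2+4e^{-b}.
\]

It remains to make $\mc K_0$ forgetful. Let $\|O\|\le 1$, with $O$ supported on $C\setminus U_j$ and a reference. By Lemma~\ref{lem:cone}, $(\Phi^{(w)}_{B^{+w},T})^*O$ is within $2e^{-w^a}$ of an operator acting trivially on $U_{j-1}\setminus B_j$. Applying $\mc R_B$, we see that $\mc K_0^*O$ is within $2e^{-w^a}$ of an operator acting trivially on $C\cap U_{j-1}$. Define $\mc K$ by
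\[
\mc K^*=\mc K_0^*-(\id-\mc R_{C\cap U_{j-1}})\,\mc K_0^*\,\mc R_{C\cap U_j}.
\]
Then $\mc K$ is forgetful, and $\|\mc K-\mc K_0\|_\diamond\le4e^{-w^a}\le4e^{-T}$.
\end{proof}

\section{Certifying Expectation Values}\label{sec:certify}

From here on the sampler plays no role, except through Theorem~\ref{thm:feasible}. All relations are at scale $b$. Put $R=R(b)$, $p=R^{d+1}$ and $\ell=R^{(d+1)^2+1}$. A \emph{gate} is any map supported on a set of diameter at most $\ell$.

\subsection{Relations Are Sparse}

We first write time evolution as a shallow circuit with rare corrections. The circuit is that of Haah, Hastings, Kothari and Low \cite{HHKL}. We need an exact expansion of its error.

\begin{lemma}\label{lem:circuit}
For real $|t|=O(\log K)$ we have $e^{itH}=(\one+\sum_{q\ge p}E_q)V$, where:
\begin{enumerate}
\item[(1)] $V$ is a unitary circuit, and conjugation by it enlarges supports by a distance $O(p^{d+1}\log K)$;
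\item[(2)] $E_q$ is a sum of at most $K^{O(q/p)}$ terms. Each has norm at most $e^{-3q+O(q/p)}$, and is a product of at most $q/p$ operators whose supports have diameter $O(p^{d+1}\log K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a coordinate direction. Take hyperplanes orthogonal to it, at half-integer positions and $4pr_0$ apart, and assign them alternately to families $0$ and $1$. Write any sum of terms of $H$ as $G+G_0+G_1$, where $G_i$ consists of the terms cut by family $i$. We claim that, as power series in $z$,
\begin{equation}\label{eq:hhkl}
e^{iz(G+G_0+G_1)}=e^{iz(G+G_1)}\,e^{-izG}\,e^{iz(G+G_0)}+O(z^{p+1}).
\end{equation}
Let $G_i(z)=e^{-izG}G_ie^{izG}$ and $Y_i=e^{-izG}e^{iz(G+G_i)}$, so that $\partial_zY_i=iG_i(z)Y_i$. The coefficients of $G_i(z)$ and $Y_i$ up to order $p$ are supported within distance $(p+1)r_0$ of family $i$. Hence $[Y_1,G_0(z)]=O(z^p)$, and
\[
\partial_z(Y_1Y_0)=i(G_0(z)+G_1(z))Y_1Y_0+O(z^p).
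\]
The function $e^{-izG}e^{iz(G+G_0+G_1)}$ solves this equation without the error term, which proves \eqref{eq:hhkl}.

Apply \eqref{eq:hhkl} to each factor, in each of the $d$ directions in turn. We obtain $V_0(z)=e^{izH}+O(z^{p+1})$, where $V_0$ is a product of $3^d$ factors $e^{\pm izH'}$. Each $H'$ is a sum of terms of $H$ that lie inside the cells of a grid of side $\Theta(p)$.

Let $Y(z)=V_0(z)^{-1}e^{izH}$. Then $\partial_zY=\Delta(z)Y$, where $\Delta=V_0^{-1}(iHV_0-\partial_zV_0)=O(z^p)$. By the product rule, $\Delta$ is a sum of $O(N)$ functions $\Delta_\mu(z)$. Each is $\pm i$ times a term $h_X$ conjugated by a partial product of the factors. Only $O(1)$ grid cells take part in this conjugation, and each contains $O(p^d)$ terms. So $\Delta_\mu$ is supported on a fixed set of diameter $O(p)$, and $\|\Delta_\mu(z)\|=O(1)$ for complex $|z|\le p^{-d}$. By Cauchy's estimate its Taylor coefficients satisfy $\|\Delta_{\mu,k}\|=O(p^{dk})$. The coefficients of each order below $p$ sum to zero, so
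\[
\Delta(z)=\sum_\mu\sum_{k\ge p}\Delta_{\mu,k}z^k .
\]
The Dyson series now writes $Y(z)-\one$ as a sum of words in the letters $\Delta_{\mu,k}z^{k+1}$, with explicit rational coefficients in $[0,1]$. We say that such a letter has order $k$. For $|z|\le e^{-3}p^{-d}$ its norm is $O(e^{-3k})$.

Take $z=t/m$ with $m=O(p^d\log K)$ large enough for this bound. Then
\[
e^{itH}=(V_0Y)^m=\Big(\prod_{j=1}^mV_0^jYV_0^{-j}\Big)V_0^m .
\]
Set $V=V_0^m$, and let $E_q$ collect the words of total order $q$ in the product. Each conjugated letter has support of diameter $O(mp)$. A word has at most $q/p$ letters. There are at most $(ep)^{q/p}$ ways to split $q$ into their orders, and $O(mN)$ choices of $(j,\mu)$ for each letter.
\end{proof}

Let $\mc J_\mu$ range over the relations $\mc Y\mc J_X(\mc X)$ for $(C,b)$ in which $\mc X$ and $\mc Y$ are Pauli maps. There are $e^{O(R^d)}$ of them. Write $\mc J(\lambda)=\sum_\mu\lambda_\mu\mc J_\mu$. The relation in Theorem~\ref{thm:feasible} has this form with $|\lambda_\mu|\le4e^{3b}$.

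\begin{lemma}\label{lem:sparse}
If $|\lambda_\mu|\le e^{4b}$ for all $\mu$, then up to a map of negligible diamond norm,
\[
\mc J(\lambda)=\mc J^{(0)}(\lambda)+\sum_{q\ge p}\mc J^{(q)}(\lambda).
\]
Here $\mc J^{(0)}(\lambda)$ is linear in $\lambda$ and is supported on a fixed set of diameter at most $\ell$ containing $C$. Each $\mc J^{(q)}(\lambda)$ is a sum of $e^{O(q/R)}$ terms, each a product of at most $q$ gates, and the diamond norms of these terms add up to at most $e^{-2q}$.
\end{lemma}

\begin{proof}
Unwinding the definitions, $\mc J_\mu$ is a sum of $O(4^{|C|})$ integrals over at most four time variables. Each integrand is a product of kernels times a map. That map consists of four left or right multiplications by evolved Pauli strings on $C^{+R}$, followed by $\mc Y$. Each evolution time is a signed sum of at most two of the variables.

In each variable the integrand is analytic, and bounded by $e^{O(M)}\bar\gamma$ in the strip $|\mathrm{Im}\,t|\le\tau$. So the trapezoidal rule with step $M^{-2}$ has error $e^{O(M)-2\pi\tau M^2}$ \cite[Theorem 5.1]{TW}. Discarding the nodes with $|t|>3(1+\beta)\log M$ costs $e^{O(M)-M^3/4}$. Both errors are negligible. We are left with a linear combination of $e^{O(R^d)}$ maps of the form just described, with coefficients $e^{O(R^d)}$ and times $O(\log K)$.

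By Lemma~\ref{lem:circuit}, each evolved Pauli string equals
\[
\Big(\one+\sum_q E_q\Big)\,VPV^\dagger\,\Big(\one+\sum_q E_q^\dagger\Big).
\]
Let $\mc J^{(0)}$ be the part that contains no $E_q$. It is supported within distance $R+O(p^{d+1}\log K)$ of $C$. Let $\mc J^{(q)}$ be the part of total order $q$. Each of its terms is a product of at most $q/p+5$ gates. For $q\ge p=R^{d+1}$, the number of terms is at most
\[
e^{O(R^d)}(q+1)^8K^{O(q/p)}=e^{O(q/R)},
\]
and each has norm at most $e^{-3q+O(q/R)}$.
\end{proof}

The expansion is explicit. For $q\le 2K$, each gate can be computed in time $2^{O(\ell^d)}$.

\subsection{An Algorithm for Finding Certificates}

\begin{definition}
A \emph{certificate} for a cell $C$ is a forgetful map $\mc K$ together with a vector $\lambda$, such that
\[
|\lambda_\mu|\le e^{4b}\ \text{ for all }\mu,\qquad\|\mc K\|_\diamond\le1+\delta,\qquad\|\id-\mc K-\mc J^{(0)}(\lambda)\|_\diamond\le\delta .
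\]
\end{definition}

\begin{lemma}\label{lem:find}
If the sampler mixes rapidly, a certificate for each cell can be found deterministically in time $2^{O(\ell^d)}$.
\end{lemma}

\begin{proof}
The constraints are convex in $(\mc K,\lambda)$ and involve only maps on $O(\ell^d)$ qubits. The diamond norm can be computed by a semidefinite program \cite{Wat}. By Lemma~\ref{lem:sparse}, $\|\mc J(\lambda)-\mc J^{(0)}(\lambda)\|_\diamond\le\delta/4$. So Theorem~\ref{thm:feasible} supplies a solution with $\delta/2$ in place of $\delta$, and with $|\lambda_\mu|\le 4e^{3b}$. Hence the feasible set contains a ball of radius $e^{-O(R^d)}$ in the free coordinates, and the ellipsoid method \cite{GLS} finds a point in it.
\end{proof}

\subsection{Summing over Histories}

We now show that any collection of certificates determines the answer. This part does not use mixing.

\begin{theorem}\label{thm:certify}
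Suppose we are given a certificate for every cell. Let $O$ have norm at most one and support of constant diameter. Then $\tr(O\rho)$ can be computed to within $5e^{-2K}$ in time $\exp(O(K^{1-c}))$, where $c=\min(\xi/3,1/(2d+2))$.
\end{theorem}

\begin{proof}
\textbf{The expansion.} Let $(\mc K_C,\lambda_C)$ be the certificate for $C$, and let $q_0=\lfloor\sqrt T/2\rfloor$. We define the \emph{defects} of $C$ as follows. There is one defect of order $q_0$, namely the gate $\id-\mc K_C-\mc J^{(0)}(\lambda_C)$. For $q\ge p$, the defects of order $q$ are the terms of $-\mc J^{(q)}(\lambda_C)$. In every case there are $e^{O(q/R)}$ defects of order $q$, each has at most $q$ gates, and their norms add up to at most $e^{-2q}$.

Let $\mc F_C$ be the sum of the defects of $C$. Then $\mc K_C+\mc F_C$ differs negligibly from $\id-\mc J(\lambda_C)$. By Lemma~\ref{lem:sound}, it fixes $\rho$ up to a negligible error.

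A \emph{round} applies $\mc K_C+\mc F_C$ to all cells of layer $1$ in a fixed order, then to those of layer $2$, and so on up to layer $d+1$. It has $O(N)$ factors, each of norm at most $1+3\delta$, so it also fixes $\rho$ up to a negligible error. Expand the round as $\mc T_0+\mc D$, where $\mc T_0$ is the product of the maps $\mc K_C$ and $\mc D$ is the sum of the terms with at least one defect.

By forgetfulness and Claim~\ref{claim:empty}, $\mc T_0^*$ sends every operator to a multiple of $\one$. Hence $\mc T_0\rho=\mc T_0\pi$, where $\pi$ is the maximally mixed state. Give each term of $\mc D$ the weight $e^q$ times its norm, where $q$ is the total order of its defects. These weights add up to $O(Ne^{-q_0})\le1/2$. Solving the equation $\rho=\mc T_0\pi+\mc D\rho$, we find that up to a negligible error
\[
\rho=\sum_{j\ge0}\mc D^j\,\mc T_0\,\pi .
\]
We call the terms in the expansion of this sum \emph{histories}. Since $\|\mc T_0\|_\diamond\le2$, the histories of total order above $2K$ contribute at most $4e^{-2K}$ in trace norm, and we discard them.

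Each remaining history has at most $2K/q_0$ defects, and at most that many rounds after the first. A defect is specified by its round, its cell, its order $q$, and one of $e^{O(q/R)}$ choices. So the number of remaining histories is
\[
K^{O(K/q_0)}e^{O(K/R)}=\exp(O(K^{1-\xi/3})).
\]

\medskip\noindent\textbf{Pruning a history.} Fix one of them, and apply the duals of its maps to $O$, starting from the end. For a given round, let $Y$ be the union of the supports of its defect gates and of the cells in which it has a defect.

We claim that just before layer $j$ of this round is processed, the current operator is supported on $(\Lambda\setminus U_j)\cup Y^{+(d+1-j)b}$. For $j=d+1$ this is Claim~\ref{claim:empty}. Suppose it holds for $j$, and let $C$ be a cell of layer $j$ that is disjoint from $Y^{+(d+1-j)b}$. The only map in this layer that touches $C$ is $\mc K_C^*$. By forgetfulness, the operator is afterwards trivial on $C\cap U_{j-1}$. Every other cell lies in $Y^{+(d+2-j)b}$. This proves the claim. Since $U_0=\Lambda$, the operator is supported on $Y^{+(d+1)b}$ once the round has been processed.

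On the other hand, if the operator is supported on a set $Y'$ when we start processing a round, then it stays supported on $(Y\cup Y')^{+(d+1)b}$ throughout that round. A map $\mc K_C^*$ on a cell disjoint from this set does nothing, because it is unital, and we delete it. Every surviving map $\mc K_C$ lies within distance $O(b)$ of the support of $O$, or of the set $Y$ belonging to its own round or the next. The defects have at most $2K$ gates in total. So after pruning, the history is a product of $m=O(K\ell^d)$ gates.

\medskip\noindent\textbf{Evaluating a history.} Regard multiplication by $O$ as one more gate. We must compute the trace of a product of $m+1$ gates applied to the product state $\pi$. We use the shifting technique of Baker \cite{Bak}.

Let $L=\lceil K^{1/(d+1)}\rceil$, and consider the $L$ diagonal shifts of the grid of side $L$. A given gate is cut by at most $d\ell$ of them, so some shift cuts only $O(m\ell/L)$ gates. Expand each cut gate into its $2^{O(\ell^d)}$ Pauli maps. Every resulting term factorizes over the cubes of the grid, and each cube has at most $L^d$ qubits, so we can evaluate it directly. By \eqref{eq:xi}, the time for one history is
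\[
\exp\big(O(K\ell^{2d+1}/L+L^d)\big)=\exp\big(O(K^{1-1/(2d+2)})\big).
\]

Finally, we sum at most $e^{K}$ terms, each a product of $K^{O(1)}$ matrices of norm at most $\exp(K^{O(1)})$. It therefore suffices to work with $K^{O(1)}$ bits of precision.
\end{proof}

\section{Applications}

We assume that the entries of the terms $h_X$ and of the observable can be read to any desired number of bits in polynomial time.

\subsection{Local Observables}

\begin{theorem}\label{thm:main}
Fix $d,r_0,\beta,C_0$ and $\alpha$. There are a constant $c=c(d,\alpha)>0$ and a deterministic classical algorithm with the following guarantee. Suppose that $H$ has a rapidly mixing sampler in the sense of Definition~\ref{def:sampler}. Given $0<\eps<1/2$ and an operator $O$ with $\|O\|\le1$ whose support has constant diameter, the algorithm computes $\tr(O\rho_\Lambda)$ to within $\eps$ in time $\exp(O(\log^{1-c}(1/\eps)))$.
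\end{theorem}

\begin{proof}
Let $K$ be the maximum of $\lceil\log(1/\eps)\rceil$ and a sufficiently large constant. Pass to the box of Lemma~\ref{lem:reduce}. Find certificates for its $O(N)$ cells by Lemma~\ref{lem:find}. By \eqref{eq:xi}, this takes time $\exp(O(\sqrt K))$. Then apply Theorem~\ref{thm:certify}. The total error is at most $6e^{-2K}\le\eps$.
\end{proof}

\subsection{The Partition Function}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
Writing $\rho^{\beta'}$ for the Gibbs state at inverse temperature $\beta'$, we have
\[
\log Z=n\log2-\sum_X\int_0^\beta\tr(h_X\rho_\Lambda^{\beta'})\,d\beta' .
\]
There are $O(n)$ terms. So it suffices to compute each integral to within $O(e^{-K})$, where $K=\log(n/\eps)+O(1)$. All the constants above are uniform over $\beta'\in(0,\beta]$. By Lemma~\ref{lem:reduce}, we may replace $\Lambda$ in each integral by a box $Q$ with at most $N=K^{O(1)}$ sites.

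For real $y$ with $|y|\,\|H_Q\|\le1$, the real part of $\tr(\rho_Q^{\beta'}e^{-iyH_Q})$ is at least $1/2$. Hence the integrand extends analytically to a strip of width $\Omega(1/N)$ around the real axis, and is bounded by $2$ there. Split $[0,\beta]$ into $O(N)$ intervals, each much shorter than this width. Gaussian quadrature with $O(K)$ nodes on each interval then has total error at most $e^{-K}$, and its weights are positive. We evaluate the integrand at these $K^{O(1)}$ nodes by Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}

On lattices at a fixed temperature, rapid mixing of a Gibbs sampler gives no quantum advantage in how the cost of computing local expectation values scales with the system size or the accuracy. The statement is asymptotic. Our exponent $c$ is small and our constants are large, and we say nothing about how the cost grows with $\beta$ or with the constants in the mixing bound.

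The proof uses three features of the problem, and we do not know how to remove any of them. Detailed balance supplies the relations, so the steady states of general Lindbladians are not covered. Mixing from worst-case initial states gives the operator norm bound \eqref{eq:relax}, so a spectral gap alone is not enough for our argument. Finally, both the grids and the evaluation of histories need the geometry of $\mathbb Z^d$. It would be interesting to know whether rapid mixing can give a superpolynomial advantage on expander graphs.

\end{document}
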